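\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\Un}{\mathbf{U}_{n,g_n}}
\newcommand{\Ud}{\mathbf{U}(\dd)}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\bM}{\overline{M}}
\newcommand{\tp}{^{\mathsf T}}

\title{Optimal spectral gap for high genus unicellular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the spectral gap of uniform one-face maps whose genus is proportional to their size. The second eigenvalue of the random walk on the core converges to $2\sqrt2/3$, and the whole map asymptotically satisfies the Riemann hypothesis for the Ihara zeta function. We deduce this from two general results. The first extends Friedman's theorem from random regular graphs to random graphs with arbitrary degrees, by a short resampling argument. The second states that, for degrees at least $3$, every graph property that holds with high probability in the configuration model also holds with high probability for a uniform one-face map with the same degrees.
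\end{abstract}

\section{Introduction}

\paragraph{High genus maps}
A map is a graph drawn on a compact oriented surface so that its faces are discs. If the genus is proportional to the number of edges, the average curvature is negative, and a uniform map is a discrete counterpart of a random hyperbolic surface. For \emph{unicellular} maps, which have a single face, the bijection of \cite{CFF13} has given access to the local limit \cite{ACCR13} and the diameter \cite{Ray15}. In sublinear genus, their short cycles have the same limit law as the short geodesics of Weil--Petersson surfaces \cite{JL23}. For triangulations, the local limit and the distances are described in \cite{BL21,BCL23,Lio26}.

\paragraph{Expansion and spectral gaps}
Louf \cite{Lou22} proved that the core of a high genus unicellular map is an expander, and deduced that the map has an induced expander containing most of its edges. Lions and Louf \cite{LL26} then found large expanders in high genus triangulations. These results bound the expansion below by an unspecified constant.

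Much more is known for the two models to which maps are usually compared. Random regular graphs are almost Ramanujan by Friedman's theorem \cite{Fri08} (see also \cite{Bor20,CGTV24}), and the spectral gap of Weil--Petersson surfaces of large genus tends to the optimal value $1/4$ \cite{AM25,HMT25}. We prove a result of the same strength for unicellular maps.

\paragraph{Optimal expansion: three results and a conjecture}
Let $g_n/n\to\theta\in(0,1/2)$, and let $\Un$ be a uniform rooted unicellular map with $n$ edges and genus $g_n$. For a graph $G$, let $1=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_{\min}$ be the eigenvalues of the simple random walk, and set $\lambda=\max(\lambda_2,-\lambda_{\min})$. Let $\rho_1\ge|\rho_2|\ge\cdots$ be the eigenvalues of the non-backtracking matrix. We write \emph{whp} for ``with probability tending to $1$''.

\begin{theorem}\label{thm:main}
For every $\eps>0$, the following hold whp.
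\begin{enumerate}
\item[(i)] The core of $\Un$ satisfies $\frac{2\sqrt2}{3}-\eps\le\lambda_2\le\lambda\le\frac{2\sqrt2}{3}+\eps$.
\item[(ii)] The whole map $\Un$ satisfies $\rho_1\ge1+5\theta$ and $|\rho_2|\le(1+\eps)\sqrt{\rho_1}$.
\end{enumerate}
\end{theorem}

So for every $\theta$, the core has asymptotically the spectral gap of a cubic Ramanujan graph. The random walk on the whole map has no uniform gap, because of the pendant trees, but the non-backtracking spectrum is not affected by them. The poles of the Ihara zeta function are the numbers $1/\rho_i$. Writing them as $\rho_1^{-s}$, part (ii) says that all of them except $s=1$ satisfy $\operatorname{Re}s\le\frac12+o(1)$. This is the asymptotic form of the Riemann hypothesis for graphs \cite{ST07}. The same statement for the Selberg zeta function of a closed hyperbolic surface means that its spectral gap is at least $\frac14-o(1)$.

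Theorem~\ref{thm:main} rests on two general results. Let $\dd$ be a sequence of degrees with sum $N$, and let $\CM(\dd)$ be the configuration model.

\begin{theorem}\label{thm:friedman}
Let $\eps>0$, and let $\dd$ vary arbitrarily with $N\to\infty$.
\begin{enumerate}
\item[(i)] Fix $\delta\ge3$. If all degrees are at least $\delta$, then whp
\[\lambda(\CM(\dd))\le\frac{2\sqrt{\delta-1}}{\delta}+\eps.\]
If moreover $N^{1-o(1)}$ degrees are equal to $\delta$, then whp $\lambda_2\ge\frac{2\sqrt{\delta-1}}\delta-\eps$.
\item[(ii)] Suppose that all degrees are at most $\log^3N$, and that $\mu=\frac1N\sum_v d_v(d_v-1)$ satisfies $\liminf\mu>1$. Then whp $|\rho_1/\mu-1|\le\eps$ and $|\rho_2|\le(1+\eps)\sqrt\mu$.
\end{enumerate}
\end{theorem}

Part (i) requires no upper bound on the degrees and no convergence of their distribution. When they are all equal, it is Friedman's theorem.

Let $\Ud$ be the graph of a uniform rooted unicellular map with degrees $\dd$.

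\begin{theorem}\label{thm:transfer}
There is a universal constant $C$ such that, for every $\dd$ with all degrees at least $3$ for which unicellular maps exist, and every function $f\ge0$ of a graph,
\[\E f(\Ud)\le C\,\big(\E f(\CM(\dd))^2\big)^{1/2}.\]
In particular, every graph property that holds whp for $\CM(\dd)$ holds whp for $\Ud$.
\end{theorem}

A random rotation system on $\CM(\dd)$ has one face with probability of order $1/N$. The method of \cite{Lou22} therefore transfers only properties that fail with probability $o(1/N)$. That is not enough here, since a single small dense subgraph can create a large eigenvalue. Theorem~\ref{thm:transfer} removes this restriction for all graph properties at once. Together with Theorem~\ref{thm:friedman}(i), it gives the upper bound of Theorem~\ref{thm:main}(i) as soon as $g_n\to\infty$.

We do not prove a lower bound matching Theorem~\ref{thm:main}(ii). We expect the following, in analogy with a conjecture of \cite{BLM18} for Erd\H os--R\'enyi graphs.

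\begin{conjecture}
For $\Un$, the ratio $|\rho_2|/\sqrt{\rho_1}$ converges to $1$ in probability.
\end{conjecture}

\paragraph{Earlier work}
Analogues of Friedman's theorem are known for random lifts \cite{BC19}, for the non-backtracking matrix of Erd\H os--R\'enyi graphs and block models \cite{BLM18}, and for directed configuration models \cite{Cos21}. To our knowledge, Theorem~\ref{thm:friedman} is new for general undirected degree sequences.

From \cite{Mas14,BLM18,Bor20} we borrow the plan of bounding a high power of a centred non-backtracking matrix, on the event that small balls contain at most one cycle. The bound is obtained there by counting paths in a trace of high order. We replace this count by a recursion based on random partitioning, a standard decoupling device. The determinant identity and the inertia computation that we use are in the spirit of the Ihara--Bass formula. The proof of Theorem~\ref{thm:transfer} reveals a matching edge by edge while tracking two cycle structures, as Kim and Wormald \cite{KW01} did for Hamilton cycles.

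\paragraph{Structure of the paper}
Section~\ref{sec:def} contains the definitions. Section~\ref{sec:strategy} states the two key propositions and deduces Theorem~\ref{thm:transfer}. The resampling argument is in Section~\ref{sec:resample}. Theorems~\ref{thm:friedman} and~\ref{thm:main} are proved in Sections~\ref{sec:cm} and~\ref{sec:maps}. The second moment estimate and two technical lemmas are proved in the appendix.

\section{Definitions}\label{sec:def}

Graphs may have loops and multiple edges, which count as cycles of length $1$ and $2$. A loop contributes $2$ to the degree and to the adjacency matrix. A graph with one vertex has $\lambda=0$ by convention. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm. Eigenvalues are counted with algebraic multiplicity.

Given $\dd=(d_v)$ with even sum $N$, let $H$ be a set of $N$ \emph{half-edges}, of which $d_v$ are attached to the vertex $v$. A uniform perfect matching $\alpha$ of $H$ defines the graph $\CM(\dd)$. We regard $\alpha$ as an involution, with permutation matrix $M$. Let $\one$ be the all-ones vector. For $U\subset H$, let $\one_U$ be its indicator vector and $I_U$ the corresponding diagonal matrix.

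A \emph{rotation system} $\sigma$ is a permutation of $H$ that acts as a single cycle on the half-edges of each vertex. The faces of the map $(\sigma,\alpha)$ are the cycles of $\sigma\alpha$. If $\sigma$ and $\alpha$ are uniform, conditioning on $\sigma\alpha$ being an $N$-cycle and choosing a uniform root gives a uniform rooted unicellular map with degrees $\dd$.

The \emph{$2$-core} of a map is obtained by deleting leaves until none is left. Its \emph{core} is obtained from the $2$-core by smoothing out the vertices of degree $2$.

A \emph{weight matrix} is a deterministic symmetric matrix $T$ indexed by $H$, with entries in $[0,1]$, such that $T_{xy}=0$ unless $x$ and $y$ are distinct half-edges of the same vertex. Its \emph{mean} is $\omega=\one\tp T\one/N$. If $T_0$ is the weight matrix with all allowed entries equal to $1$, then $T_0M$ is the \emph{non-backtracking matrix}.

A \emph{walk of length $k$} from $x_1$ to $y_k$ is a sequence $(x_1,y_1,\dots,x_k,y_k)$ in which $x_i\ne y_i$ belong to the same vertex, and $x_{i+1}=\alpha(y_i)$ for $i<k$. Its \emph{weight} is $\prod_iT_{x_iy_i}$. The entries of $(TM)^{k-1}T$ are thus the total weights of walks of length $k$.

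We set
\[\Delta=\log^3N,\qquad R=\log^4N,\]
and we let $\ell$ be the power of $2$ such that $(\log\log N)^2\le\ell<2(\log\log N)^2$. The letter $\Lambda$ stands for a deterministic quantity of size $N^{o(1)}$, which may change from line to line. For instance, $(\ell\Delta)^{O(\ell^2)}\le\Lambda$.

\section{Strategy of proof}\label{sec:strategy}

Both parts of Theorem~\ref{thm:friedman} come from the next proposition, applied to two different weight matrices.

\begin{prop}\label{prop:spectral}
Fix $0<\eps<c$. Suppose that all degrees are at most $\Delta$, and let $T$ be a weight matrix with mean $\omega\ge1+c$. Assume that whp
\begin{equation}\label{eq:growth}
\sum_{\text{walks of length $k$ from $x$}}(\text{weight})^2\le R^2\qquad\text{for all $x\in H$ and $k\le\ell$.}
\end{equation}
Then whp $TM$ has exactly one eigenvalue of modulus larger than $1+\eps$, and this eigenvalue is $(1+o(1))\omega$.
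\end{prop}

The proof compares two ways of measuring a matrix $A$ that counts walks of length $k$. Its rows are short by \eqref{eq:growth}, although $\|A\|$ might be exponentially large. If two copies of $A$ are joined by an independent random matching, the centred product has norm about $\|A\|$ times the length of a row, which is far less than $\|A\|^2$. We create this independence by resampling a sparse random set of edges, at a polylogarithmic cost. Doubling the length of the walks then multiplies the norm by a polylogarithmic factor only.

For Theorem~\ref{thm:transfer}, let $\sigma$ be a uniform rotation system independent of $\alpha$, and put
\[Y=\P(\sigma\alpha\text{ is an $N$-cycle}\mid\alpha).\]
The first moment of $Y$ was bounded in \cite{Lou22}, building on \cite{BCP19}.

\begin{lem}[{\cite[Lemma 4.1]{Lou22}}]\label{lem:first}
If all degrees are at least $3$ and the number of vertices plus $N/2$ is odd, then $\E Y\ge(2+o(1))/(3N)$, uniformly in $\dd$.
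\end{lem}

The parity condition is forced by Euler's formula. We bound the second moment in Appendix~\ref{app:second}.

\begin{prop}\label{prop:second}
There is a universal $C$ such that $\E Y^2\le C/N^2$ whenever all degrees are at least $3$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We have $\E f(\Ud)=\E[Yf(\CM(\dd))]/\E Y$. Apply the Cauchy--Schwarz inequality, Lemma~\ref{lem:first} and Proposition~\ref{prop:second}. The finitely many sequences with $N$ small only affect the constant.
\end{proof}

\section{Resampling the middle edge}\label{sec:resample}

This section proves Proposition~\ref{prop:spectral}, whose assumptions are in force throughout. We start with local estimates, proved in Appendix~\ref{app:local}.

\begin{lem}\label{lem:local}
If all degrees are at most $\Delta$, then whp the following hold.
\begin{enumerate}
\item[(a)] Every ball of radius $\ell$ contains at most one cycle, and there are at most $\sqrt N$ cycles of length at most $\ell$.
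\item[(b)] For all $k\le\ell^2+1$, the number $w_k=\frac1N\one\tp(TM)^{k-1}T\one$ satisfies $|w_k-\omega^k|\le N^{-1/3}$.
\item[(c)] If $\mu\ge1$, then for all $x$ and $k\le\ell$ there are at most $R^2\mu^k$ walks of length $k$ from $x$.
\end{enumerate}
\end{lem}

Under (a), \emph{at most two walks of a given length $k\le\ell$ join two given half-edges.} Indeed, such walks stay in a ball with at most one cycle. In the universal cover of a unicyclic graph, at most two lifts of a vertex lie at a given distance from a given vertex.

We also need the matrix Bernstein inequality for random permutations.

\begin{theorem}[{\cite[Corollary 10.3]{MJCFT14}}]\label{thm:bernstein}
Let $(X_{ij})_{1\le i,j\le r}$ be Hermitian matrices of dimension $D\ge2$, with $\sum_{i,j}X_{ij}=0$ and $\|X_{ij}\|\le K$. Put $s^2=\frac1r\|\sum_{i,j}X_{ij}^2\|$. If $\pi$ is a uniform permutation, then $\E\|\sum_iX_{i\pi(i)}\|\le C(s\sqrt{\log D}+K\log D)$ for a universal $C$.
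\end{theorem}

Let $\bM=M-\one\one\tp/N$. The main estimate is the following.

\begin{lem}\label{lem:power}
Whp, $\|(T\bM)^\ell\|\le\exp(\ell^{3/4})$.
\end{lem}

\begin{proof}
Put $p=\ell^{-2}$ and $q_\ell=1$. For the powers of two $k<\ell$, put $q_k=q_{2k}-2p$. For large $N$ we have $q_k\ge1/2$ and $(q_k/q_{2k})^{2k}\ge1/2$.

Keep each edge independently with probability $q_k$, and let $U_k$ be the set of half-edges of the kept edges. Define
\[\bM_k=I_{U_k}MI_{U_k}-\frac{\one_{U_k}\one_{U_k}\tp}{q_kN},\qquad A_k=(T\bM_k)^{k-1}T.\]
The matrix $A_k$ is symmetric, and $\|A_k\|\le(3\Delta)^\ell\le\Lambda$. Let $\mathcal G_k$ be the event that Lemma~\ref{lem:local}(a) and \eqref{eq:growth} hold in the subgraph of kept edges. Set $e_k=\E[\one_{\mathcal G_k}\|A_k\|]$. We will show that, for a universal $C$,
\begin{equation}\label{eq:recursion}
1+e_{2k}\le(\log N)^C(1+e_k).
\end{equation}
Since $e_1\le\Delta$, this gives $e_\ell\le\exp(O(\sqrt\ell\log\ell))$. Now $\mathcal G_\ell$ holds whp, and $(T\bM)^\ell=A_\ell\bM$ with $\|\bM\|\le1$. The lemma then follows from Markov's inequality.

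\medskip\noindent\emph{Step 1: the coupling.}
Write $q=q_{2k}$. Given $(\alpha,U_{2k})$, treat the edges of $U_{2k}$ independently. With probability $q_k/q$ an edge is put in $U_k$. Otherwise it is declared \emph{special} and is given one of its two orientations, each with probability $p/q$. Let $H^-$ and $H^+$ be the sets of tails and heads of special edges. Define
\[M^*=I_{H^-}MI_{H^+},\qquad \widetilde A=A_k\Big(M^*-\frac{\one_{H^-}\one_{H^+}\tp}{pN}\Big)A_k,\qquad \kappa=\frac pq\Big(\frac{q_k}q\Big)^{2k-2}\ge\frac1{2\ell^2}.\]
The set $U_k$ has the required law, and $\mathcal G_{2k}\subset\mathcal G_k$.

\medskip\noindent\emph{Step 2: averaging $\widetilde A$ recovers $A_{2k}$.}
We claim that on $\mathcal G_{2k}$,
\begin{equation}\label{eq:average}
\big\|\E[\widetilde A\mid\alpha,U_{2k}]-\kappa A_{2k}\big\|\le3\ell R^2.
\end{equation}
Expand both matrices. A term is a sequence $(x_1,y_1,\dots,x_{2k},y_{2k})$, with weight $\prod T_{x_iy_i}$, in which each of the $2k-1$ junctions $(y_i,x_{i+1})\in U_{2k}^2$ is labelled as a step or a jump. A \emph{step} comes from $M$. It requires $x_{i+1}=\alpha(y_i)$ and involves one edge. A \emph{jump} comes from the rank one part. It involves two edges, those of $y_i$ and of $x_{i+1}$. Call the term \emph{degenerate} if some edge is involved twice.

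In a non-degenerate term the junctions are independent. Compared with its value in $A_{2k}$, the middle junction is multiplied on average by $p/q$, and every other junction by $q_k/q$. This is clear for steps. For jumps it follows from
\[\frac{(p/q)^2}{pN}=\frac pq\cdot\frac1{qN},\qquad\frac{(q_k/q)^2}{q_kN}=\frac{q_k}q\cdot\frac1{qN}.\]
Hence non-degenerate terms cancel in \eqref{eq:average}. A degenerate term with $j$ jumps contributes at most its weight times $(pN)^{-j}$ in absolute value.

Consider first the degenerate terms without jumps. These are walks that repeat an edge, so they go round a cycle $\mathcal C$ of length at most $\ell$. Let $E_{\mathcal C}$ be the matrix of their total weights. By (a), the matrices $E_{\mathcal C}$ of different cycles occupy disjoint rows and disjoint columns. Each entry of $E_{\mathcal C}$ comes from at most two walks. Cut each walk at a junction on $\mathcal C$, for which there are at most $\ell$ indices and $2\ell$ half-edges. Apply \eqref{eq:growth} to the second part and to the reversal of the first. We obtain
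\[\Big\|\sum_{\mathcal C}E_{\mathcal C}\Big\|\le\max_{\mathcal C}\|E_{\mathcal C}\|_{\rm HS}\le(2\cdot2\ell^2R^4)^{1/2}=2\ell R^2.\]

A term with $j\ge1$ jumps consists of $j+1$ walks. At most $\Lambda N^{j-1}$ such terms have given endpoints, so terms with jumps contribute at most $\Lambda/N$ to each entry. If the term is degenerate, then either two of its walks are within distance $1$ of each other, or one of them is within distance $\ell$ of a cycle of length at most $\ell$. By (a), there are at most $\Lambda N^{j+1/2}$ such terms. Their contributions to all the entries therefore sum to at most $\Lambda\sqrt N$ in absolute value. The squared Hilbert--Schmidt norm of this part is at most $(\Lambda/N)\Lambda\sqrt N=o(1)$. This proves \eqref{eq:average}.

\medskip\noindent\emph{Step 3: $\widetilde A$ is small.}
On $\mathcal G_k$, every row and column of $A_k$ has Euclidean norm at most $2R$. Indeed, the terms without jumps contribute at most $\sqrt2R$, by \eqref{eq:growth} and the bound of two walks per entry. The other terms contribute at most $\Lambda/\sqrt N$.

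Let $r=|H^-|=|H^+|$, which is binomial with mean $pN$. Replacing $pN$ by $r$ in the definition of $\widetilde A$ gives a matrix $\widetilde A'$ (zero if $r=0$) such that
\[\E\|\widetilde A-\widetilde A'\|\le\Lambda\,\E|1-r/(pN)|=o(1).\]

Condition on $U_k$, on the restriction of $\alpha$ to $U_k$, and on $H^-$ and $H^+$. This determines $A_k$ and $\mathcal G_k$, and $\alpha$ induces a uniform bijection from $H^-$ to $H^+$. For $x\in H^-$, let $a_x$ be column $x$ of $A_k$ minus the average of these columns over $H^-$. Define $b_y$ for $y\in H^+$ in the same way. Then
\[\widetilde A'=\sum_{x\in H^-}a_xb_{\alpha(x)}\tp.\]
On $\mathcal G_k$, all these vectors have norm at most $4R$. Moreover $\sum a_xa_x\tp\preceq A_k^2$ and $\sum b_yb_y\tp\preceq A_k^2$. We apply Theorem~\ref{thm:bernstein} to
\[X_{xy}=\begin{pmatrix}0&a_xb_y\tp\\ b_ya_x\tp&0\end{pmatrix},\qquad\text{with } D=2N,\quad K=16R^2,\quad s\le4R\|A_k\|.\]
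This gives $\E[\one_{\mathcal G_k}\|\widetilde A\|]\le CR^2\log N\,(1+e_k)$.

By \eqref{eq:average} and Jensen's inequality, $\kappa e_{2k}\le3\ell R^2+\E[\one_{\mathcal G_k}\|\widetilde A\|]$. This proves \eqref{eq:recursion}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
We work on the events of Lemmas~\ref{lem:local} and~\ref{lem:power}. As $\|T\bM\|\le\Delta$, for all $k$ we have
\begin{equation}\label{eq:allpowers}
\|(T\bM)^k\|\le\Delta^\ell\exp(k\ell^{-1/4}).
\end{equation}
For large $N$, the matrix $I-zT\bM$ is therefore invertible on the disc $|z|\le(1+\eps)^{-1}$. Since $TM-T\bM$ has rank one, on this disc
\[\det(I-zTM)=\det(I-zT\bM)\Big(1-\sum_{k\ge0}s_kz^{k+1}\Big),\qquad s_k=\frac1N\one\tp(T\bM)^kT\one.\]

We have $s_0=\omega$. For $1\le k\le\ell^2$, expand each factor $\bM$. This writes $s_k$ as a sum of $2^k$ terms $(-1)^jw_{k_0}\cdots w_{k_j}$ with $k_0+\dots+k_j=k+1$. By Lemma~\ref{lem:local}(b),
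\[s_k=\omega^{k+1}(1-1)^k+O(\Lambda N^{-1/3})=O(\Lambda N^{-1/3}).\]
By \eqref{eq:allpowers} and $\log\Delta\le3\sqrt\ell$, the terms with $k>\ell^2$ sum to $o(1)$.

The last factor in the determinant is thus $1-\omega z+o(1)$, uniformly on the disc. On the boundary circle, $|1-\omega z|\ge(c-\eps)/(1+\eps)$. By Rouch\'e's theorem there is exactly one zero in the disc, and it satisfies $\omega z=1+o(1)$.
\end{proof}

\section{The configuration model is an optimal expander}\label{sec:cm}

\begin{proof}[Proof of Theorem~\ref{thm:friedman}(ii)]
Take $T=T_0/\sqrt\mu$. Its mean is $\sqrt\mu$, and \eqref{eq:growth} is Lemma~\ref{lem:local}(c). Apply Proposition~\ref{prop:spectral}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:friedman}(i)]
Let $W$ be the isometry from functions on vertices to functions on $H$ given by $W_{xv}=d_v^{-1/2}$ if $x$ is attached to $v$, and $W_{xv}=0$ otherwise. The matrix $Q=W\tp MW$ is the normalised adjacency matrix, so its eigenvalues are the $\lambda_i$.

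\medskip\noindent\emph{Reduction to bounded degrees.}
Split each vertex into vertices with degrees between $\delta$ and $2\delta-1$. The original matrix $Q$ is a compression of the new one, so by Cauchy interlacing the splitting cannot decrease $\lambda$. For the upper bound we may therefore assume $\delta\le d_v<2\delta$.

\medskip\noindent\emph{The non-backtracking random walk.}
Let $K$ be the weight matrix whose allowed entries at $v$ equal $1/(d_v-1)$, and put $T=\sqrt{\delta-1}\,K$. The mean of $T$ is $\sqrt{\delta-1}$. The squares in each row of $T$ sum to $(\delta-1)/(d_v-1)\le1$, so \eqref{eq:growth} always holds. Since $KM\one=\one$, Proposition~\ref{prop:spectral} shows that whp $1$ is a simple eigenvalue of $KM$, and that all other eigenvalues have modulus at most $(1+o(1))/\sqrt{\delta-1}$.

\medskip\noindent\emph{Counting negative eigenvalues.}
Write $\nu(\cdot)$ for the number of negative eigenvalues of a symmetric matrix. Fix $u$ with $(\delta-1)^{-1}<u<(\delta-1)^{-1/2}$, and put $z_0=(\delta-1)u$. By the above, whp, for $z\in[0,z_0]$ the matrix $M-zK$ is singular only at $z=1$, where its kernel has dimension one. The matrix $-M-zK$ is never singular on this interval. Since $\nu(\pm M)=N/2$, we get
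\[\nu(M-z_0K)\le N/2+1,\qquad\nu(-M-z_0K)=N/2.\]

The block of $K$ at $v$ has eigenvalue $1$ on constants and $-1/(d_v-1)$ on their orthogonal complement. Hence $z_0K\succeq u(\delta WW\tp-I)$, and
\[\nu(\pm M+uI-u\delta WW\tp)\le\nu(\pm M-z_0K).\]
The matrix $\pm M+uI$ has $N/2$ negative eigenvalues, and its inverse is $(\pm M-uI)/(1-u^2)$. Comparing the two Schur complements in
\[\begin{pmatrix}\pm M+uI&W\\W\tp&(u\delta)^{-1}I\end{pmatrix}\]
gives
\[\nu(\pm M+uI-u\delta WW\tp)=\frac N2+\nu\Big(\frac{I}{u\delta}-\frac{\pm Q-uI}{1-u^2}\Big).\]
So $Q$ has at most one eigenvalue, and $-Q$ has none, larger than
\[u+\frac{1-u^2}{u\delta}=\frac{(\delta-1)u+u^{-1}}{\delta}.\]
Taking $u$ close to $(\delta-1)^{-1/2}$ proves the upper bound.

\medskip\noindent\emph{The lower bound.}
Return to the original degrees and fix $r$. Perform $\lfloor\sqrt N\rfloor$ trials. Each trial starts at an untouched vertex of degree $\delta$ and reveals its neighbourhood breadth first, up to depth $r+1$. It is aborted as soon as an edge leads anywhere other than to an untouched vertex of degree $\delta$.

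A trial touches $O(1)$ vertices, so each one succeeds with conditional probability $N^{-o(1)}$. Whp two trials succeed. The graph then contains two induced, non-adjacent copies of the ball of radius $r$ in the $\delta$-regular tree, with all their vertices of degree $\delta$. The top adjacency eigenvalue of this ball tends to $2\sqrt{\delta-1}$ as $r\to\infty$. The min-max principle concludes the proof.
\end{proof}

\section{Back to unicellular maps}\label{sec:maps}

Let $\dd$ be the degree sequence of $\core(\Un)$, with sum $N$. Let $n_2$ be the number of vertices of degree $2$ in the $2$-core. Euler's formula gives
\begin{equation}\label{eq:euler}
\sum_v(d_v-2)=4g_n-2,\qquad 4g_n\le N\le2n.
\end{equation}

A rooted map with a marked half-edge of its core is specified by four choices: a rooted core, a distribution of $n_2$ subdivision points among its edges, a plane forest grafted in the corners of the $2$-core, and a root. The number of possibilities for the last three depends only on $N$, $n_2$ and $n$. Consequently, given $(\dd,n_2)$, the graph of the core is distributed as $\Ud$. The $2$-core is obtained from it by subdividing the edges according to an independent uniform weak composition of $n_2$.

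The following lemma is proved in Appendix~\ref{app:degrees}.

\begin{lem}\label{lem:degrees}
Whp, all degrees of $\Un$ are $O(\log^2n)$, and its core has at least $N/\log^7N$ vertices of degree $3$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We condition on $(\dd,n_2)$, where $\dd$ satisfies the bounds of Lemma~\ref{lem:degrees}. Theorem~\ref{thm:friedman} holds along arbitrary sequences, so it is uniform in this conditioning. Part (i) follows from Theorem~\ref{thm:friedman}(i) with $\delta=3$ and Theorem~\ref{thm:transfer}.

We turn to (ii). Closed non-backtracking walks stay in the $2$-core, so the map and its $2$-core have the same non-zero non-backtracking eigenvalues. Let $f(G)$ be the probability that the random subdivision of $G$ described above violates (ii). As $f\le1$, Theorem~\ref{thm:transfer} reduces the problem to showing that $\E f(\CM(\dd))\to0$.

Let $\dd^+$ be $\dd$ with $n_2$ further degrees equal to $2$. We can build $\CM(\dd^+)$ from $\CM(\dd)$ by adding these vertices one at a time. When $N+2j$ half-edges are present, the new vertex has $N+2j+1$ equally likely options. It is inserted in an edge, in one of two directions, or it forms an isolated loop. The last option is never used with probability at least $\exp(-n_2/N)\ge\exp(-n/4g_n)$, which is bounded below. On this event, the subdivision is given by a uniform weak composition, independent of $\CM(\dd)$.

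It is therefore enough to prove (ii) for $\CM(\dd^+)$. By \eqref{eq:euler}, its parameter $\mu$ satisfies
\[\mu-1=\frac{\sum_vd_v(d_v-2)}{N+2n_2}\ge\frac{3(4g_n-2)}{2n}=6\theta+o(1),\]
and Theorem~\ref{thm:friedman}(ii) applies.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:second}}\label{app:second}

If $\sigma$ and $\sigma'$ are independent rotation systems, then $\E Y^2$ is the probability that $\sigma\alpha$ and $\sigma'\alpha$ are both $N$-cycles. We reveal $\alpha$ gradually.

\paragraph{Induced permutations}
Let $\pi$ be a permutation of a set $X$, and let $S\subset X$. Let $\beta$ be a matching of $X\setminus S$, extended by the identity on $S$. Write $\pi^\beta$ for the first return map of $\pi\beta$ on $S$. If $\alpha$ consists of $\beta$ and of a matching $\alpha'$ of $S$, then the first return map of $\pi\alpha$ on $S$ is $\pi^\beta\alpha'$. So if $\pi\alpha$ is a single cycle, then so is $\pi^\beta\alpha'$.

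For two permutations of the same set of even size, let $h(\pi,\pi')$ be the probability that $\pi\alpha$ and $\pi'\alpha$ are both single cycles, where $\alpha$ is a uniform matching. Let $\Gamma(\pi,\pi')$ be the $4$-regular graph with red edges $\{x,\pi x\}$ and blue edges $\{x,\pi'x\}$. Let $L$ be its number of loops, and $D$ its number of pairs of parallel non-loop edges.

\begin{lem}\label{lem:endgame}
There are universal $\eta\in(0,1)$ and $C$ such that the following holds. If $\pi,\pi'$ act on $m$ points, with $L\le m^{3/4}/2$ and $D\le\eta m/2$, then $h(\pi,\pi')\le C/m^2$.
\end{lem}

\begin{proof}
Consider a pair $(\pi,\pi')$ on $k$ points, and reveal a uniform edge $\beta=\{x,y\}$ of $\alpha$. If $x$ and $y$ are adjacent in $\Gamma$, then $\pi\alpha$ or $\pi'\alpha$ has a fixed point. There are at least $2k-L-D$ adjacent pairs, so this happens with probability
\[t_k\ge\frac4k-\frac{2(L+D)}{k^2}.\]
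Define a Markov chain, indexed by $k=m,m-2,\dots$, that chooses a uniform \emph{non-adjacent} pair $\beta$ and moves to $(\pi^\beta,\pi'^\beta)$. Set
\[a(k)=k^{3/4},\qquad b(k)=\eta k^{3/2}m^{-1/2}+k^{7/8}.\]
Let $k_0$ be a large constant, chosen after $\eta$; we may assume $m>k_0$. Stop the chain at the first index $\tau$ at which $\tau\le k_0$, $L_\tau>a(\tau)$ or $D_\tau>b(\tau)$. The sum $\sum_{k\le m}(a(k)+b(k))/k^2$ is bounded, and $k$ runs over even integers. Hence
\begin{equation}\label{eq:tau}
h(\pi,\pi')\le\E\prod_{\tau<k\le m}(1-t_k)\le C\,\frac{\E\tau^2}{m^2}.
\end{equation}
It remains to bound $\E\tau^2$.

\medskip\noindent\emph{Drift of $L$ and $D$.}
A step deletes the edges at $x$ and $y$ and creates at most four edges, so the increments of $L$ and $D$ are bounded. Up to $O(1/k)$ in total variation, $x$ and $y$ are independent uniform points, and they are at distance at least $4$ in $\Gamma$. In that case the new red edges are as follows, and similarly for blue.
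\begin{itemize}
\item If $\pi$ fixes neither point, they are $\{\pi^{-1}x,\pi y\}$ and $\{\pi^{-1}y,\pi x\}$.
\item If $\pi$ fixes $x$ but not $y$, the only one is $\{\pi^{-1}y,\pi y\}$, and symmetrically.
\item If $\pi$ fixes both points, there is none.
\end{itemize}
A new loop thus requires one of $x,y$ to carry a loop and the other to be an endpoint of a parallel pair. A new parallel pair requires one of them to carry a loop, or both to be endpoints of parallel pairs. On the other hand, a loop or parallel pair is destroyed when one of its endpoints is chosen. The conditional drifts therefore satisfy
\[\E[L_{k-2}-L_k]\le-\frac{2L_k}k+C\Big(\frac{L_kD_k}{k^2}+\frac1k\Big),\qquad
\E[D_{k-2}-D_k]\le-\frac{4D_k}k+C\Big(\frac{D_k^2}{k^2}+\frac{L_k+1}k\Big).\]
Take $\eta$ small and then $k_0$ large. Before $\tau$ we have $D_k\le2\eta k$, and:
\begin{itemize}
\item if $L_k\ge0.9\,a(k)$, the drift of $L$ is at most $-1.7\,a(k)/k\le a(k-2)-a(k)$;
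\item if $D_k\ge0.9\,b(k)$, the drift of $D$ is at most $-3.3\,b(k)/k\le b(k-2)-b(k)$.
\end{itemize}

\medskip\noindent\emph{Tail of $\tau$.}
Suppose that $\tau=j>k_0$ and $L_j>a(j)$. Let $k>j$ be the last index visited with $L_k<0.9\,a(k)$, which exists by the assumption on $L_m$. From the next step until $j$, the process $L-a$ has non-positive drift and bounded increments. Yet it rises by $0.1\,k^{3/4}-O(1)$ in fewer than $k$ steps. For given $j$ and $k$, Azuma's inequality bounds the probability of this by $C\exp(-c\sqrt k)$.

The same argument applies to $D-b$. Summing over $k>j$ gives $\P(\tau=j)\le C\exp(-c'\sqrt j)$. So $\E\tau^2$ is bounded, and \eqref{eq:tau} concludes the proof.
\end{proof}

\paragraph{The two rotation systems disagree often}
We claim that, with probability $1-e^{-cN}$, any two of $\sigma,\sigma^{-1},\sigma',\sigma'^{-1}$ agree on at most $2N/3$ half-edges. A rotation system never agrees with its inverse, as all degrees are at least $3$.

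For the other pairs, the numbers $Z_v$ of agreements at the different vertices are independent, and $\E Z_v=d_v/(d_v-1)\le d_v/2$. A uniform cyclic permutation of $d$ points agrees with a given one on $k<d$ specified points with probability $(d-1-k)!/(d-1)!$. It follows that $\E\binom{Z_v}k\le(k+1)/k!$ for all $k$, and so $\E2^{Z_v}\le2e$. A Chernoff bound proves the claim.

\paragraph{Revealing most of the matching}
Fix $\sigma,\sigma'$ as in the claim. Put $\xi=\eta/100$ and $m=2\lfloor\xi N/2\rfloor$. Let $S$ be the set of half-edges of $m/2$ uniformly chosen edges of $\alpha$, and let $\beta$ be the rest of $\alpha$. Given $(S,\beta)$, the matching on $S$ is uniform. By Lemma~\ref{lem:endgame}, it suffices to show that $\Gamma=\Gamma(\sigma^\beta,\sigma'^\beta)$ satisfies $L\le m^{3/4}/2$ and $D\le\eta m/2$ with probability $1-O(N^{-2})$.

Condition on $x\in S$. The four neighbours of $x$ in $\Gamma$ are the first points of $S$ along the trajectories
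\[\gamma x,\quad\gamma\beta\gamma x,\quad\gamma\beta\gamma\beta\gamma x,\quad\dots\qquad\text{for }\gamma\in\{\sigma,\sigma^{-1},\sigma',\sigma'^{-1}\}.\]
Reveal $S$ and $\beta$ along these trajectories. Each new point lies in $S$ with probability $\xi+o(1)$. Otherwise its partner is uniform among the points not yet examined.

With probability $1-O(\log^4N/N)$, all four trajectories stop within $\log^2N$ steps, and each revealed partner is at distance at least $4$ in $\Gamma(\sigma,\sigma')$ from all points examined before. On this event there is no loop at $x$, and two trajectories that have separated never meet again. Two given trajectories can then share their endpoint only if their permutations agree at every partner they visit. This has probability at most
\[o(1)+\sum_{j\ge0}\big(\tfrac23+o(1)\big)^j(\xi+o(1))\le4\xi.\]
Summing over $x$ and over the six pairs of trajectories, we get $\E L=O(\log^4N)$ and $\E D\le13\xi m$.

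Finally, generate $(S,\beta)$ from a uniform ordering of $H$: the first $m$ elements form $S$, and the others are matched consecutively. A transposition of this ordering changes $O(1)$ edges of $\Gamma$. By Azuma's inequality, $L$ and $D$ are within $N^{2/3}$ of their means with probability $1-O(\exp(-cN^{1/3}))$. This gives the required bounds for large $N$, and proves Proposition~\ref{prop:second}.\qed

\section{Proof of Lemma~\ref{lem:local}}\label{app:local}

\paragraph{Part (a)}
Exploring a ball of radius at most $\ell^2+1$ reveals at most $\Lambda$ edges. Each of them closes a cycle with conditional probability at most $\Lambda/N$. The ball thus contains a cycle with probability at most $\Lambda/N$, and two cycles with probability at most $\Lambda/N^2$. A union bound and Markov's inequality give (a).

\paragraph{Part (b)}
The total weight of all sequences $(x_1,y_1,\dots,x_k,y_k)$ is $(N\omega)^k$. Those that repeat a vertex account for at most $\Lambda N^{k-1}$ of it. Any other sequence is a walk with probability $N^{1-k}(1+O(k^2/N))$. A walk that repeats a vertex contains a cycle, so by the estimate above the expected number of such walks is at most $\Lambda$. Hence $\E w_k=\omega^k+O(\Lambda/N)$.

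Switching two edges changes $Nw_k$ by at most $\Lambda$. By Azuma's inequality, $|w_k-\omega^k|\le N^{-1/3}$ with probability $1-\exp(-N^{1/3-o(1)})$.

\paragraph{Part (c)}
Explore breadth first from a vertex $v$. Let $Z_j$ be the number of half-edges at vertices at distance $j$ from $v$, excluding those through which these vertices were discovered. Stage $j$ reveals at most $Z_j$ edges. Each of them adds at most $\Delta$ to $Z_{j+1}$, with conditional mean at most $\mu'=\mu N/(N-\Lambda)$. So for $0\le t\le1/\Delta$,
\[\E\big[e^{tZ_{j+1}}\mid\text{earlier stages}\big]\le\exp\big(\mu't(1+t\Delta)Z_j\big).\]
For $k\le\ell$, put $t_k=(3\ell\Delta\mu'^k)^{-1}$ and $t_j=\mu't_{j+1}(1+t_{j+1}\Delta)$ for $j<k$. By downward induction,
\[t_j\le(1+1/\ell)^{k-j}\mu'^{k-j}t_k\le\frac1{\ell\Delta}.\]
Hence $\E e^{t_kZ_k}\le e^{t_0\Delta}\le e$. By Markov's inequality and a union bound, whp $Z_k\le9\ell\Delta\mu'^k\log N$ for all $v$ and all $k\le\ell$.

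There are at most $Z_j$ vertices at distance $j+1$ from $v$. Under (a), the number of walks of length $k$ from a half-edge of $v$ is therefore at most $2\Delta(1+\sum_{j<k}Z_j)$. For large $N$ this is at most $\mu^k\log^8N$.\qed

\section{Proof of Lemma~\ref{lem:degrees}}\label{app:degrees}

\paragraph{Maximal degree}
By \cite{CFF13}, the graph of $\Un$ can be sampled as follows. Take a uniform plane tree with $n$ edges. Take an independent uniform permutation of its vertices with $n+1-2g_n$ cycles, all of odd length. Then merge the vertices of each cycle.

Listed in random order, the cycle lengths are i.i.d.\ with law proportional to $t^k/k$ on odd integers $k$, conditioned to sum to $n+1$. Choose $t$ so that the unconditioned sum has mean $n+1$. Since $\theta\in(0,1/2)$, this value of $t$ converges to a limit in $(0,1)$. By the local limit theorem, the conditioning has probability of order $n^{-1/2}$. So whp all cycles have length $O(\log n)$.

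The offspring numbers of the tree are, up to a cyclic shift, i.i.d.\ geometric variables conditioned on their sum. Its degrees are thus also $O(\log n)$ whp. The first claim follows.

\paragraph{Vertices of degree $3$}
Condition on $N$, which determines the number of vertices of the core, and label these vertices at random. By Section~\ref{sec:maps}, the core is uniform among unicellular maps of this size and genus with all degrees at least $3$. A sequence $\dd$ therefore has probability proportional to $\E Y/\prod_vd_v$, where $\E Y$ is computed for $\dd$. By Lemma~\ref{lem:first}, this law has density $O(N)$ with respect to the law proportional to $1/\prod_vd_v$.

Under the latter law, group the vertices in pairs. Condition on the degree sum of each pair, and on the degree of the leftover vertex if there is one. The pairs become independent. In a pair with sum $s$, the splitting $(3,s-3)$ has the largest weight, so it has probability at least $1/s$.

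If all degrees are at most $\Delta$, there are at least $N/(3\Delta)$ pairs, each with sum at most $2\Delta$. By a Chernoff bound, the event that all degrees are at most $\Delta$ and fewer than $N/\log^7N$ equal $3$ has probability at most $\exp(-cN/\Delta^2)$. This absorbs the factor $O(N)$, and the first claim completes the proof.\qed

\end{document}
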